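\documentclass[12pt,reqno]{amsart}
\usepackage[T1]{fontenc}
\usepackage{amssymb,enumitem,hyperref}
\usepackage[margin=1in]{geometry}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{cor}[theorem]{Corollary}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{definition}[theorem]{Definition}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}

\newcommand{\R}{\mathbb R}
\newcommand{\CC}{\mathbb C}
\newcommand{\cs}{\mathcal S}
\newcommand{\ep}{\varepsilon}
\newcommand{\la}{\lambda}
\newcommand{\step}[1]{\smallskip\noindent\textbf{#1}}

\begin{document}
\title[Inscribed rectangles]{A sharp area inequality for rectangles inscribed in Jordan curves}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Every Jordan curve contains the vertices of a rectangle, but for curves without
regularity little is known about which rectangles occur. We consider the plane set
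formed by the pairs of side lengths of all inscribed rectangles, degenerate ones
included. We prove that its connected component through the origin surrounds an area
at least as large as the area surrounded by the curve. Equality holds for circles, and
the inequality is valid for every plane continuum. As a corollary, a Jordan curve with
diameter $D$ and enclosed area $A$ inscribes rectangles of every prescribed area up to
a threshold of order $A/\log(D^2/A)$, and this order is optimal. The proof is finite
dimensional. It consists in doubling the variables of a generating function of an
area-preserving map of the plane.
\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}

Inscription problems for plane curves go back to Toeplitz \cite{To}, who asked in 1911
whether every Jordan curve contains the four vertices of a square; see \cite{Ma} for a
survey. All the rectangles inscribed in a compact set $K\subset\CC$ can be recorded in
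its \emph{shape set}
\begin{equation}\label{eq:shape}
\cs(K)=\big\{(|u|,|v|);\ u\perp v \text{ and } z,\,z+u,\,z+v,\,z+u+v\in K
\text{ for some } z\big\},
\end{equation}
where $u$ and $v$ are allowed to vanish. In these terms Toeplitz's question is whether
$\cs(K)$ meets the diagonal away from the origin. Two kinds of results describe
\eqref{eq:shape} when the curve has some regularity.

\begin{enumerate}[wide, labelindent=0pt, label={(\roman*)}]
\setlength\itemsep{.1in}
\item If $K$ is a smooth Jordan curve, Greene and Lobb \cite{GL1} proved that $\cs(K)$
meets every open ray of the quadrant. After their work \cite{GL2} on spectral
invariants, Asano and Ike \cite{AI1} extended this to curves along which a primitive
of the Liouville form can be defined by approximation. That class contains the
rectifiable curves and those of finite $p$-variation with $p<2$; see \cite{AI2,LP}.

\item If $K$ is piecewise smooth, Schwartz \cite{Sc2} considered paths of inscribed
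rectangles, with vertices in the cyclic order of $K$, whose side lengths run from one
axis to the other. By means of an identity akin to that of Tao \cite{Ta}, he showed
that the resulting curve in $\cs(K)$, closed up along the axes, has signed area equal
up to sign to the area bounded by $K$.
\end{enumerate}

However, these statements do not pass to an arbitrary Jordan curve, because rectangles
inscribed in approximating curves may degenerate. In that generality Vaughan (see
\cite{Me}) proved that there is at least one inscribed rectangle, and Schwartz
\cite{Sc1} that all but at most four points of the curve are vertices of one.
Vaughan's theorem has recently been extended to continua separating the plane
\cite{MV}. The strongest quantitative result we know of is due to Greene and Lobb
\cite{GL3}: if a Jordan curve has diameter $D$ and bounds an area $A$, the angles
between the diagonals of its inscribed rectangles form a set of measure at least
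$4A/D^2$.

Two natural questions are left open by these works. The first is whether anything
remains of Schwartz's formula for a general curve. The formula presupposes a path of
rectangles and counts area with sign and multiplicity, so that even for a polygon it
does not say how much of the plane $\cs(K)$ surrounds. The second is whether one can
prescribe the area of an inscribed rectangle. The derivative formula of \cite{GL3} can
be used to bound from below the area of the union of the segments joining $0$ to
$\cs(K)$. But this union can be much larger than the region surrounded by $\cs(K)$,
and the bound says nothing about which intermediate values are attained.

The purpose of this article is to answer both questions, with no regularity
assumption. Write $\widehat X$ for the union of a compact set $X$ with the bounded
components of its complement, and $\cs_0(K)$ for the connected component of $\cs(K)$
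containing the origin. Our results are summarized below; see Theorem~\ref{thm:main}
and Section~\ref{sec:appl} for the full statements.

\begin{theorem}\label{thm:intro}
Let $K\subset\CC$ be a Jordan curve, or more generally a compact connected set. Let $D$
be its diameter, and assume that the area $A$ of $\widehat K$ is positive. Then
\begin{equation}\label{eq:intro}
\big|\widehat{\cs_0(K)}\big|\ \ge\ A,
\end{equation}
with equality when $K$ is a circle. Moreover, $K$ inscribes a rectangle of area
exactly $s$ whenever
\[
0<s\le \frac{A}{2+2\log(D^2/A)},
\]
and the logarithm cannot be removed.
\end{theorem}

The main theorem of \cite{GL3} follows from \eqref{eq:intro} in a few lines, now for
all continua. We also obtain a quantitative form of the theorem of \cite{MV}. On the
other hand we do not settle Toeplitz's question: inequality \eqref{eq:intro} allows
$\cs_0(K)$ to meet the diagonal at the origin only.

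We now describe the method. The symplectic arguments in \cite{AI1,GL2,GL3} apply Floer
homology or microlocal sheaves to the torus $K\times K$. We work instead with an
area-preserving map $\phi$ of the plane that moves only points close to $K$, and with
a generating function $f(q,\xi)$ of $\phi$, in which $q$ is the midpoint of $z$ and
$\phi(z)$. Borrowing the doubling of variables from the theory of viscosity solutions
\cite{CIL}, we form
\[
f(q,\xi)+f(q',\xi')-\frac{\la}{2}|q-q'|^2 .
\]
The critical points of this function are rectangles $z,\phi(z),w,\phi(w)$ whose sides
have ratio $\la$. Its min-max value is twice Viterbo's invariant \cite{Vi} of $\phi$ at
$\la=0$, and tends to the invariant of $\phi^2$ as $\la\to\infty$. Both invariants are
close to $A$, so the min-max value drops by about $A$. We then bound this drop by the
area which the critical points surround in the plane of side lengths. Bounds in terms
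of the area of a planar shadow are familiar from Lagrangian cobordisms \cite{CS}. The
version needed here has to retain a single connected component.

The paper is organized as follows. Section~\ref{sec:prelim} collects some facts on
plane sets, min-max values and generating functions. Section~\ref{sec:flow} estimates
the invariants of $\phi$ and $\phi^2$, and Section~\ref{sec:variation} bounds the
variation of a min-max value by an area. The doubled function is studied in
Section~\ref{sec:doubling}. The main theorem is proved in Section~\ref{sec:proof}, and
its consequences are listed in Section~\ref{sec:appl}.

Throughout, $|X|$ is the Lebesgue measure of a set $X$, a continuum is a nonempty
compact connected set, and gradients on $\CC$ are viewed as complex numbers. The letter
$C$ stands for a constant whose exact value plays no role.

\section{Preliminary material}\label{sec:prelim}

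Apart from the definition of the shape set, the contents of this section are
classical. We include short proofs where the form we need differs from the usual one.

\subsection{Elements of plane topology}

A compact set $X\subset\R^2$ is called \emph{full} if $\widehat X=X$. Star-shaped
compact sets are full, and a full set containing $X$ contains $\widehat X$.

\begin{lemma}\label{lem:top}
Let $X\subset\R^2$ be compact, and let $X^\rho$ be its closed $\rho$-neighborhood.
\begin{enumerate}[label=\emph{(\roman*)}]
\item The sets $\widehat{X^\rho}$ decrease to $\widehat X$ as $\rho\downarrow0$.
\item If $X_0$ is a component of $X$ and $\rho>0$, then $X$ is the disjoint union of two
compact sets $X',X''$ with $X_0\subset X'\subset (X_0)^\rho$.
\item If $X$ is a continuum with more than one point and $\rho>0$, there is a smooth
Jordan domain $U\supset\widehat X$ with $\partial U\subset X^\rho$.
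\end{enumerate}
\end{lemma}

\begin{proof}
A point outside $\widehat X$ is joined to infinity by a path at positive distance from
$X$, which gives (i). Item (ii) holds because a component of a compact space is the
intersection of its clopen neighborhoods. For (iii), take the image of a circle of
radius close to $1$ under a Riemann map from $\{|z|>1\}$ onto the complement of
$\widehat X$.
\end{proof}

Let $K$ be a continuum of diameter $D$. The set $\cs(K)$ is compact and lies in the
quarter disc of radius $D$. Since $K$ is connected, $\cs(K)$ meets the axes exactly in
\begin{equation}\label{eq:axes}
\big([0,D]\times\{0\}\big)\cup\big(\{0\}\times[0,D]\big),
\end{equation}
and this set is contained in $\cs_0(K)$.

\subsection{Min-max values}

\begin{definition}
A smooth function $F$ on $\R^n$ is \emph{admissible} if $F=Q+B$, where $Q$ is a
nondegenerate quadratic form and $B,\nabla B$ are bounded. A smooth family
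$F_x=Q_x+B_x$, with $x$ in an interval, is admissible if these bounds are locally
uniform in $x$. The \emph{trace} of such a family is the plane set
\[
\Lambda(F)=\big\{(x,\partial_xF_x(\xi));\ \nabla F_x(\xi)=0\big\}.
\]
\end{definition}

If $Q$ has index $k$, then $H_k(\R^n,\{F\le -R\};\mathbb Z/2)$ is one dimensional for
large $R$. The \emph{min-max value} $\mu(F)$ is the infimum of the $r$ such that its
generator is represented by a cycle in $\{F\le r\}$. The following properties can be
found in \cite{Vi} and \cite[Appendix B]{Ro}.

\begin{proposition}\label{prop:minmax}
Let $F$ and $G$ be admissible.
\begin{enumerate}[label=\emph{(\roman*)}]
\item The number $\mu(F)$ is a critical value of $F$. It is invariant under linear
changes of variables, and it equals $\max F$ if $Q$ is negative definite.
\item The function $(\xi,\xi')\mapsto F(\xi)+G(\xi')$ has min-max value $\mu(F)+\mu(G)$.
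\item If $F$ and $G$ have the same quadratic part, then $|\mu(F)-\mu(G)|\le\sup|F-G|$.
\end{enumerate}
\end{proposition}

\begin{lemma}\label{lem:family}
Let $(F_x)$ be an admissible family, and set $m(x)=\mu(F_x)$.
\begin{enumerate}[label=\emph{(\roman*)}]
\item Over a compact interval, one can replace $(F_x)$ by a family $Q+B_x$, with $Q$
fixed and $B$ compactly supported, without changing $m$ or the values of
$(x,\partial_xF_x,F_x)$ at critical points. The new family is constant on every
interval on which the old one is.
\item The function $m$ is locally Lipschitz. Wherever $m'(x)$ exists, it lies between
the minimum and the maximum of $\partial_xF_x$ over the critical points of $F_x$ with
value $m(x)$.
\item If the set of critical values of $F_x$ does not depend on $x$, then $m$ is constant.
\item If $F\le G$ are admissible and their quadratic parts have the same index, then
$\mu(F)\le\mu(G)$.
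\end{enumerate}
\end{lemma}

\begin{proof}
(i) Let $M_x$ be the matrix of $Q_x$, and solve $\dot P_x=-\frac12M_x^{-1}\dot M_xP_x$
starting from the identity. Then $Q_x\circ P_x$ is a fixed form $Q$. Multiply
$B_x\circ P_x$ by $\chi(\xi/R)$, where $\chi$ is a cutoff equal to $1$ on the unit ball.
For large $R$, no convex combination of the functions before and after the cutoff has
a critical point in $\{|\xi|\ge R\}$. All these combinations thus have the same critical
values, which form a null set by Sard's theorem. By Proposition~\ref{prop:minmax} they
have the same min-max value.

(ii) We may use the family given by (i), for which the Lipschitz property follows from
Proposition~\ref{prop:minmax}(iii). Fix $x_0$ and a number $y$ larger than the maximum
in the statement. Consider $x$ close to $x_0$ and a thin band $|F_x-m(x_0)|\le\delta$.
In this band, $\partial_xF_x<y$ near the critical points, and $|\nabla F_x|$ is bounded
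below elsewhere. A large multiple of $-\nabla F_x/|\nabla F_x|^2$, suitably cut off,
thus gives a vector field $V_x$ with $\partial_xF_x+V_x\cdot\nabla F_x\le y$ in the band.
Transporting cycles by its flow yields $m(x)\le m(x_0)+y(x-x_0)$ for $x$ slightly
larger than $x_0$. Reversing the parameter gives the other bound.

(iii) This follows from the continuity of $m$ and Sard's theorem.

(iv) The quadratic parts satisfy $Q_F\le Q_G$. Every form between them is negative on a
maximal negative subspace of $Q_G$ and positive on a maximal positive subspace of
$Q_F$, hence nondegenerate. Now apply (ii) to $(1-x)F+xG$.
\end{proof}

\subsection{Generating functions for planar flows}

Let $H$ be a smooth compactly supported function on $\CC$, and let $\phi_t$ be the flow
of $\dot z=i\nabla H(z)$. We use Sikorav's theorem \cite{Si} in the following form; see
also \cite[Section 4]{Vi}.

\begin{proposition}\label{prop:gf}
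For $t\in[0,2]$ there are functions $f_t(q,\xi)=Q(\xi)+B_t(q,\xi)$ on $\CC\times\R^N$,
where $Q$ is nondegenerate, $B$ is smooth and compactly supported and $B_0=0$, with the
following property. The set $\{\partial_\xi f_t=0\}$ is parametrized bijectively by
$z\in\CC$, smoothly in $(t,z)$, and at the point with parameter $z$ we have
\begin{equation}\label{eq:gf}
q=\frac{z+\phi_t(z)}{2},\qquad i\nabla_qf_t=\phi_t(z)-z,\qquad
\partial_tf_t=H(\phi_t(z)).
\end{equation}
\end{proposition}

More generally, let $F=Q(\xi)+B(q,\xi)$, where $Q$ is nondegenerate, $B$ and $\nabla B$
are bounded, and $B$ vanishes for large $|q|$. We set
\begin{equation}\label{eq:c}
c(F)=\lim_{\ep\downarrow0}\ \mu\Big(F-\frac\ep2|q|^2\Big).
\end{equation}
By Lemma~\ref{lem:family}(iv) this is an increasing limit, and it is at most $\sup|B|$.
The critical points of $F-\frac\ep2|q|^2$ stay in a compact set, so $c(F)$ is a critical
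value of $F$. Furthermore $c(F)$ is $1$-Lipschitz in $B$ for the supremum norm, and it
is unchanged if a nondegenerate form in new variables is added to $F$. For a smooth
family $(F_t)_{t\in[0,1]}$ of such functions with the same $Q$, we deduce two rules
from Sard's theorem and Lemma~\ref{lem:family}(ii):
\begin{enumerate}[label=(R\arabic*)]
\item If the set of critical values of $F_t$ does not depend on $t$, then $c(F_t)$ is
constant.
\item If $\alpha\le\partial_tF_t\le\beta$ wherever $\partial_\xi F_t=0$, then
$\alpha\le c(F_1)-c(F_0)\le\beta$.
\end{enumerate}

Finally, if $f$ and $g$ generate two maps $\phi$ and $\psi$ as in
Proposition~\ref{prop:gf}, we write
\[
(f\star g)(q,\xi,\xi')=f(q,\xi)+g(q,\xi').
\]
By \eqref{eq:gf}, the critical points of $f\star g$ correspond to the pairs $(z,w)$ such
that
\begin{equation}\label{eq:star}
w=\phi(z)\quad\text{and}\quad z=\psi(w).
\end{equation}

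\section{The area inequality}

This section contains the proof of Theorem~\ref{thm:intro}. The first two subsections
are independent of each other, and rectangles appear only in the third.

\subsection{Two estimates for a planar flow}\label{sec:flow}

The next lemma is a version of Viterbo's computation \cite{Vi} of the capacity of a
disc. We adapt his arguments to definition \eqref{eq:c}.

\begin{lemma}\label{lem:flow}
Let $U$ be a smooth Jordan domain, $\mathcal N$ a neighborhood of $\partial U$ and
$0<\delta<|U|$. There is a Hamiltonian $H$ whose flow fixes every point outside
$\mathcal N$, and whose generating function $f=f_1$ satisfies
\[
c(f)=|U|-\delta\qquad\text{and}\qquad c(f\star f)\le|U|+\delta .
\]
\end{lemma}

\begin{proof}
Put $T=|U|-\delta$. Choose a collar of $\partial U$ in $\overline U\cap\mathcal N$ with area
less than $\delta$. Let $H$ vanish outside $U$, increase from $0$ to $T$ as a function of
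the collar coordinate, and equal $T$ on the rest of $U$. We take $0$ and $T$ to be its
only critical values. Every nonconstant orbit is then a Jordan curve in the collar,
enclosing an area larger than $T$.

\step{Step 1: The value of $c(f)$.}
Critical points of $f_t$ correspond to fixed points $z$ of $\phi_t$. Write
$z_s=\phi_s(z)$ and differentiate $f_s$ along the point with parameter $z$. By
\eqref{eq:gf}, the critical value is
\[
tH(z)-\frac12\int_0^t\big\langle i(z_s-z),\dot z_s\big\rangle\,ds .
\]
The last term is the signed area of the loop $(z_s)_{s\le t}$. It vanishes for a
constant orbit and exceeds $T$ in absolute value otherwise. Hence for $0<t\le1$ the only
critical value of $f_t$ in $(0,T]$ is $tT$.

Since $B_0=0$ and $\partial_tB_t(q,0)=H(q)$ at $t=0$, we have
\[
f_t\ \ge\ Q(\xi)+tH(q)-Ct|\xi|-Ct^2\ \ge\ Q(\xi)-\sqrt t\,|\xi|^2+tH(q)-Ct^{3/2}.
\]
For small $t>0$, Lemma~\ref{lem:family}(iv) and Proposition~\ref{prop:minmax} give
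$c(f_t)\ge tT-Ct^{3/2}>0$. As $c(f_t)$ is a critical value, continuous in $t$ and zero at
$t=0$, it equals $tT$ on all of $[0,1]$.

\step{Step 2: The identity $c(f\star f)=c(f_2)$.}
By \eqref{eq:star}, the critical points of $f_{1-t}\star f_{1+t}$ are parametrized by
the fixed points $z$ of $\phi_2$, with $w=\phi_{1-t}(z)$. For a given $z$, the critical
value has $t$-derivative $-H(w)+H(z)=0$. Rule (R1) thus yields
$c(f_1\star f_1)=c(f_0\star f_2)=c(f_2)$.

\step{Step 3: Displacement.}
A compactly supported area-preserving diffeomorphism maps $\overline U$ into an open
square of area $|U|+\delta/2$. That square is displaced by a translation through one
side length. Cutting off the linear Hamiltonian of this translation and conjugating
back, we obtain a compactly supported $G$ with $\max G-\min G\le|U|+\delta$, whose flow
satisfies $\psi_1(\overline U)\cap\overline U=\emptyset$. Let $(g_s)$ generate $(\psi_s)$.

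The fixed points of $\psi_1\circ\phi_t$ lie outside $\overline U$, where $H=0$. Hence the
critical values of $f_t\star g_1$ do not depend on $t\in[0,2]$. Applying (R2), (R1) and
(R2) again, we get
\[
c(f_2)+\min G\ \le\ c(f_2\star g_1)\ =\ c(g_1)\ \le\ \max G .
\]
Together with Step 2, this proves the lemma.
\end{proof}

\subsection{Upper bound for the variation of a min-max value}\label{sec:variation}

Lemma~\ref{lem:family}(ii) bounds the increase of a min-max value by the area under any
graph that lies above the trace. We now replace this by the area surrounded by the
trace, and we discard any part of the trace that is detached from the axis
$L=\R\times\{0\}$.

\begin{proposition}\label{prop:area}
Let $(F_x)_{x\in\R}$ be an admissible family which is constant on $(-\infty,0]$ and on
$[1,\infty)$. Assume that
\[
\Lambda(F)\subset L\cup\Lambda'\cup\Lambda'',
\]
where $\Lambda',\Lambda''$ are compact subsets of $\{y\ge0\}$ and $\Lambda''$ is disjoint
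from $L\cup\Lambda'$. Let $E$ be the complement in $\{y>0\}$ of the unbounded component
of $\{y>0\}\setminus\Lambda'$. Then
\[
\mu(F_1)-\mu(F_0)\le|E| .
\]
\end{proposition}

\begin{proof}
By Lemma~\ref{lem:family}(i) we may assume that $F_x=Q+B(x,\xi)$, where $B$ and all its
first derivatives are bounded. The modifications made below preserve this form.

\step{Step 1: Moving the trace.}
We use the classical composition formula for generating functions \cite{Ch,Si}. A
compactly supported function $W(X,\eta)$ with small $C^2$ norm defines an
area-preserving diffeomorphism $\Theta:(x,\eta)\mapsto(X,Y)$ through
\[
x=X+\partial_\eta W(X,\eta),\qquad Y=\eta+\partial_XW(X,\eta).
\]
With two new variables $u,\eta\in\R$, set
\begin{equation}\label{eq:comp}
\widetilde F_X(u,\eta,\xi)=F_{X+u}(\xi)-\eta u+W(X,\eta).
\end{equation}
Write $x=X+u$. The critical points of $\widetilde F_X$ are given by $\nabla F_x(\xi)=0$,
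$\eta=\partial_xF_x(\xi)$ and $u=\partial_\eta W$. At such a point
\begin{equation}\label{eq:values}
\partial_X\widetilde F_X=\eta+\partial_XW,\qquad
\widetilde F_X=F_x(\xi)+W-\eta\,\partial_\eta W .
\end{equation}
In particular $\Lambda(\widetilde F)=\Theta(\Lambda(F))$. Moreover
\begin{equation}\label{eq:ends}
\mu(\widetilde F_X)=\mu(F_X)\quad\text{whenever } W(X,\cdot)\equiv0 .
\end{equation}
Indeed, for $0\le s\le1$ the function $F_{X+su}(\xi)-\eta u$ has the same critical values
as $F_X$, and for $s=0$ its min-max value is $\mu(F_X)$.

The group of compactly supported area-preserving diffeomorphisms of the plane is
connected \cite{Mo,Sm}. Each of its elements is therefore a finite product of maps
$\Theta$ as above. By iterating \eqref{eq:comp}, we can move the trace by any element of
this group without changing the min-max value for large $|x|$.

\step{Step 2: Straightening.}
Fix $\delta>0$. There is a closed region $Z\supset\{y\le0\}\cup E$, bounded by a smooth
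embedded line that agrees with $L$ outside a compact set, such that
\[
|Z\cap\{y>0\}|\le|E|+\delta .
\]
To construct it, take a thin polygonal neighborhood of $\overline E$, add the lower
half-plane and fill in the holes. This adds little area, because $\{y>0\}\setminus E$ is
open and connected. Then join the remaining pieces to the lower half-plane by thin
corridors and round the corners.

Choose a smooth compactly supported $v\ge0$ with $\int v=|Z\cap\{y>0\}|$. By the smooth
Schoenflies theorem and Moser's theorem \cite{Mo}, a compactly supported
area-preserving diffeomorphism $\Theta_0$ maps $Z$ onto $\{y\le v(x)\}$. Step 1 provides
a new family whose trace is contained in the union of the disjoint closed sets
\[
\Lambda_1=\Theta_0(L\cup\Lambda')\subset\{y\le v(x)\}
\qquad\text{and}\qquad \Lambda_2=\Theta_0(\Lambda'').
\]

\step{Step 3: Discarding $\Lambda_2$.}
Let $\chi$ be smooth and compactly supported, equal to $1$ near $\Lambda_2$ and to $0$
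near $\Lambda_1$. Apply \eqref{eq:comp} with $W=\tau\chi$, for a small $\tau>0$. The
corresponding map $\Theta$ fixes $\Lambda_1\cup\Lambda_2$ pointwise, so the trace does not
change. By \eqref{eq:values}, the critical values over $\Lambda_2$ increase by $\tau$.
Repeat this operation $n$ times, and call $m_n(x)$ the resulting min-max value.

By \eqref{eq:ends} there is $x_1$, independent of $n$, such that $m_n(-x_1)=\mu(F_0)$ and
$m_n(x_1)=\mu(F_1)$. By Lemma~\ref{lem:family}(ii), the Lipschitz constant of $m_n$ is at
most the supremum of $|y|$ over $\Lambda_1\cup\Lambda_2$. Thus $m_n$ is bounded on
$[-x_1,x_1]$ uniformly in $n$, whereas the critical values over $\Lambda_2$ are at least
$n\tau-C$. For large $n$, every critical point with value $m_n(x)$ therefore lies over
$\Lambda_1$. Lemma~\ref{lem:family}(ii) now gives $m_n'\le v$ almost everywhere on
$[-x_1,x_1]$, whence
\[
\mu(F_1)-\mu(F_0)\le\int v\le|E|+\delta .
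\]
Letting $\delta\to0$ finishes the proof.
\end{proof}

\subsection{Doubling the variables}\label{sec:doubling}

Given a generating function $f$ and $\ep>0$, we introduce for $\la\ge0$ the admissible
family
\begin{equation}\label{eq:Phi}
\Phi_\la(q,q',\xi,\xi')=f(q,\xi)+f(q',\xi')-\frac\la2|q-q'|^2
-\frac\ep2\big(|q|^2+|q'|^2\big).
\end{equation}
The last term only serves to make the quadratic part nondegenerate. The \emph{shape} of
a critical point of $\Phi_\la$ is the pair $(a,\la a)$, where $a=|q-q'|$.

\begin{proposition}\label{prop:double}
Let $K$ be a continuum containing $0$, with $A=|\widehat K|>0$. Let $0<\delta<A$ and
$\kappa>0$. One can choose $f$ and $\ep$ so that the following holds.
\begin{enumerate}[label=\emph{(\roman*)}]
\item For every $\la\ge0$, the shape of every critical point of $\Phi_\la$ lies within
distance $\kappa$ of $\cs(K)$.
\item For all large $\la$ we have $\mu(\Phi_0)-\mu(\Phi_\la)\ge A-5\delta$.
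\end{enumerate}
\end{proposition}

\begin{proof}
Let $D$ be the diameter of $K$. By compactness there is $\sigma\in(0,\kappa/2)$ such that
the side lengths of any rectangle with vertices in $K^\sigma$ are within $\kappa$ of
$\cs(K)$. Lemma~\ref{lem:top}(iii) gives a smooth Jordan domain $U\supset\widehat K$ with
$\partial U\subset K^{\sigma/4}$. Let $\phi=\phi_1$ and $f$ be given by
Lemma~\ref{lem:flow} with $\mathcal N=K^{\sigma/2}$. Choose $\ep>0$ so small that
\begin{equation}\label{eq:eps}
\ep(D+\sigma)\le\sigma\qquad\text{and}\qquad
\mu\Big(f-\frac\ep2|q|^2\Big)\ge c(f)-\frac\delta2 .
\end{equation}

\step{Step 1: Critical points.}
Consider a critical point of $\Phi_\la$, and set $d=q-q'$. The vectors
$p=\nabla_qf(q,\xi)$ and $p'=\nabla_qf(q',\xi')$ satisfy
\begin{equation}\label{eq:crit}
p=\la d+\ep q,\qquad p'=-\la d+\ep q' .
\end{equation}
By \eqref{eq:gf}, the map $\phi$ sends $q-ip/2$ to $q+ip/2$. If $p\ne0$, both points
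therefore belong to $K^{\sigma/2}$, and $|q|\le D+\sigma$. The same is true for $(q',p')$.

If $p\neq0$ and $p'\ne0$, then \eqref{eq:eps} and \eqref{eq:crit} show that the four
points
\[
q\pm\frac{i\la d}{2},\qquad q'\pm\frac{i\la d}{2}
\]
belong to $K^\sigma$. They form a rectangle with sides $|d|$ and $\la|d|$, so (i) holds.

If $p\ne0$ and $p'=0$, then \eqref{eq:crit} gives $d=\frac{\ep}{\la+\ep}\,q$. Hence
$|d|\le D+\sigma$ and $\la|d|\le\sigma$, and the shape is within $2\sigma$ of the set
\eqref{eq:axes}. The case $p=0$, $p'\ne0$ is symmetric. If $p=p'=0$, then
$(2\la+\ep)d=0$ and the shape is the origin. This proves (i).

\step{Step 2: The two ends.}
By Proposition~\ref{prop:minmax}(ii), Lemma~\ref{lem:flow} and \eqref{eq:eps},
\begin{equation}\label{eq:zero}
\mu(\Phi_0)=2\mu\Big(f-\frac\ep2|q|^2\Big)\ge2|U|-3\delta .
\end{equation}
Next let $M=\sup|\nabla_qf|$ and $\la>0$. Since
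$f(q',\xi')\le f(q,\xi')+\frac\la4|d|^2+M^2/\la$, we have
\[
\Phi_\la\ \le\ (f\star f)(q,\xi,\xi')-\frac\ep2|q|^2-\frac\la4|d|^2+\frac{M^2}{\la}.
\]
The quadratic parts of the two sides have the same index, and the variable $d$ splits
off on the right. Lemma~\ref{lem:family}(iv), Proposition~\ref{prop:minmax}(ii) and
Lemma~\ref{lem:flow} thus yield
\begin{equation}\label{eq:infty}
\mu(\Phi_\la)\le c(f\star f)+\frac{M^2}{\la}\le|U|+2\delta
\qquad\text{for }\la\ge M^2/\delta .
\end{equation}
Subtracting \eqref{eq:infty} from \eqref{eq:zero} and using $|U|\ge A$, we obtain (ii).
\end{proof}

\subsection{Proof of the area inequality}\label{sec:proof}

It remains to identify the plane of Proposition~\ref{prop:area} with the plane of side
lengths.

\begin{theorem}\label{thm:main}
Every continuum $K\subset\CC$ satisfies $\big|\widehat{\cs_0(K)}\big|\ge|\widehat K|$.
Equality holds when $K$ is a circle.
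\end{theorem}

\begin{proof}
For a circle of diameter $D$, the shape set consists of \eqref{eq:axes} and a quarter
circle of radius $D$. Both areas are then $\pi D^2/4$.

In general we may assume that $0\in K$ and $A=|\widehat K|>0$. We fix $0<\delta<A$ and
abbreviate $\cs=\cs(K)$, $\cs_0=\cs_0(K)$.

\step{Step 1: Choice of the parameters.}
By Lemma~\ref{lem:top}(i) there is $\rho>0$ such that the full set
$V=\widehat{(\cs_0)^{3\rho}}$ satisfies $|V|\le|\widehat{\cs_0}|+\delta$. By
Lemma~\ref{lem:top}(ii), $\cs$ is the disjoint union of compact sets $\cs',\cs''$ with
$\cs_0\subset\cs'\subset(\cs_0)^\rho$. Since $\cs_0$ contains \eqref{eq:axes}, the set
$\cs''$ lies in the open quadrant. Choose $0<\kappa<\rho$ such that
\[
T'=(\cs')^\kappa\qquad\text{and}\qquad T''=(\cs'')^\kappa
\]
are disjoint and $T''$ lies in the open quadrant. Note that $T'\subset V$.

Let $(\Phi_\la)$ be given by Proposition~\ref{prop:double}. For $\la_1>0$, consider the
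open sector $\Omega$ and its closed truncation $\Delta$:
\[
\Omega=\{(a,b);\ 0<b<\la_1a\},\qquad
\Delta=\overline\Omega\cap\{a^2+b^2\le(D+\kappa)^2\}.
\]
We take $\la_1$ so large that Proposition~\ref{prop:double}(ii) holds for $\la=\la_1$,
that $T''\subset\Omega$, and that both straight sides of $\Delta$ lie in $V$. The last
requirement can be met because $\cs_0$ contains \eqref{eq:axes}. For $0\le\la\le\la_1$,
the shapes of all critical points of $\Phi_\la$ belong to $\Delta\cap(T'\cup T'')$.

\step{Step 2: The trace.}
Let $\la(x)$ be smooth, equal to $\la_1$ for $x\le0$ and to $0$ for $x\ge1$, with
$\la'<0$ on $(0,1)$. Set $F_x=\Phi_{\la(x)}$, so that
$\partial_xF_x=\frac12|\la'(x)|\,|q-q'|^2$. Consider the two maps
\[
(x,a)\mapsto\big(a,\la(x)a\big)\qquad\text{and}\qquad
(x,a)\mapsto\Big(x,\frac12|\la'(x)|a^2\Big).
\]
On $(0,1)\times(0,\infty)$ both are diffeomorphisms onto their images, and both have
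Jacobian $|\la'(x)|a$ in absolute value. They therefore induce an area-preserving
diffeomorphism $J$ from $\Omega$ onto the half-strip $(0,1)\times(0,\infty)$, which takes
rays from the origin to vertical rays. Define
\[
\Lambda'=\Big\{\Big(x,\frac12|\la'(x)|a^2\Big);\ 0\le x\le1,\
(a,\la(x)a)\in\Delta\cap T'\Big\},\qquad \Lambda''=J(\Delta\cap T'').
\]
These sets are compact, $\Lambda''$ is disjoint from $L\cup\Lambda'$, and
$\Lambda(F)\subset L\cup\Lambda'\cup\Lambda''$. With $E$ as in
Proposition~\ref{prop:area}, we conclude that
\begin{equation}\label{eq:AE}
A-5\delta\le\mu(\Phi_0)-\mu(\Phi_{\la_1})=\mu(F_1)-\mu(F_0)\le|E| .
\end{equation}

\step{Step 3: Conclusion.}
We claim that $E\subset J(\Omega\cap V)$. A point of $\{y>0\}$ outside the half-strip is
joined to infinity by a vertical ray avoiding $\Lambda'$. So let $P\in\Omega\setminus V$.
If $P\notin\Delta$, the outward ray from $P$ avoids $\Delta\cap T'$. If $P\in\Delta$, follow
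a path from $P$ to infinity in the complement of the full set $V$. It cannot touch the
straight sides of $\Delta$, so it reaches the circular side without leaving $\Omega$, and
from there we continue along the outward ray. In both cases the image under $J$ is a
path from $J(P)$ to infinity in $\{y>0\}\setminus\Lambda'$. The claim follows.

Hence $|E|\le|V|\le|\widehat{\cs_0}|+\delta$. We insert this into \eqref{eq:AE} and let
$\delta\to0$.
\end{proof}

\subsection{Applications}\label{sec:appl}

In this last subsection $K$ is a continuum with diameter $D$ and $A=|\widehat K|>0$. This
covers all Jordan curves, all continua that separate the plane, and all continua of
positive measure. Rectangles are now understood to be nondegenerate.

\begin{cor}\label{cor:appl}
The following statements hold.
\begin{enumerate}[label=\emph{(\roman*)}]
\item If $0<s\le D^2$ and
\begin{equation}\label{eq:threshold}
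s\Big(1+\log\frac{D^2}{s}\Big)\le A,
\end{equation}
then $K$ inscribes a rectangle of area $s$. In particular this is so for
$0<s\le A/(2+2\log(D^2/A))$.
\item If $0<b\le A/(2D)$, then $K$ inscribes a rectangle whose shorter side has length $b$.
\item The set of $\theta\in(0,\pi)$ such that $K$ inscribes a rectangle whose diagonals
meet at angle $\theta$ has measure at least $4A/D^2$.
\end{enumerate}
\end{cor}

\begin{proof}
(i) Let $m$ be the maximum of $ab$ on $\cs_0(K)$. The set
$\{(a,b)\in[0,D]^2;\ ab\le m\}$ is star-shaped, so it contains $\widehat{\cs_0(K)}$. Its
area is $m(1+\log(D^2/m))$, which is strictly increasing in $m\in[0,D^2]$.
Theorem~\ref{thm:main} and \eqref{eq:threshold} thus give $m\ge s$. Since $\cs_0(K)$ is
connected and contains the origin, $ab$ takes the value $s$ on it. For the last
assertion, put $\ell=1+\log(D^2/A)\ge1$. When $s=A/(2\ell)$, condition
\eqref{eq:threshold} reads $\log(2\ell)\le\ell$, which is true.

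(ii) Argue in the same way with $\min(a,b)$ in place of $ab$. The star-shaped set
$\{(a,b)\in[0,D]^2;\ \min(a,b)\le m\}$ has area at most $2mD$.

(iii) The union of the segments joining $0$ to $\cs(K)$ is compact and star-shaped, so
its area is at least $A$. A rectangle whose shape has polar angle $\varphi$ has diagonals
meeting at angle $2\varphi$. The area of this union is therefore at most $D^2/4$ times
the measure in question.
\end{proof}

Item (iii) is the theorem of Greene and Lobb \cite{GL3} when $K$ is a Jordan curve. We
finish by showing that the threshold in (i) has the right order. Regions under a
hyperbola were used for a related purpose in \cite{Ko,KP}.

\begin{proposition}
For $r\ge2$, let $K_r$ be the boundary of $\{(x,y)\in[0,r]^2;\ xy\le1\}$. Then
$A=1+2\log r$ and $D^2=2r^2$, and every rectangle inscribed in $K_r$ has area at most $2$.
Consequently Corollary~\ref{cor:appl}(i) becomes false if the right-hand side of
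\eqref{eq:threshold} is multiplied by any constant larger than $2$. Moreover, there is no
$c>0$ such that every Jordan curve inscribes a rectangle of area at least $cA$.
\end{proposition}

\begin{proof}
The values of $A$ and $D$ are immediate. Translate an inscribed rectangle down and to
the left until it touches both axes. Its vertices stay in the quadrant and still
satisfy $xy\le1$. If its sides are $a$ and $b$, then for some $\varphi\in[0,\pi/2]$ two of
its vertices are
\[
(a\cos\varphi+b\sin\varphi,\ a\sin\varphi)\qquad\text{and}\qquad
(a\cos\varphi,\ a\sin\varphi+b\cos\varphi).
\]
Hence $ab\sin^2\varphi\le1$ and $ab\cos^2\varphi\le1$, so that $ab\le2$. Finally, the
left-hand side of \eqref{eq:threshold} equals $2A$ at $s=2$, and $A\to\infty$ as
$r\to\infty$.
\end{proof}

\begin{thebibliography}{99}

\bibitem{AI1} Asano, T. and Ike, Y. (2024). The rectifiable rectangular peg problem.
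arXiv:2412.21057.

\bibitem{AI2} Asano, T. and Ike, Y. (2026). Liouville regular Jordan curves.
arXiv:2609.11598.

\bibitem{Ch} Chaperon, M. (1984). Une id\'ee du type ``g\'eod\'esiques bris\'ees'' pour les
syst\`emes hamiltoniens. \textit{C. R. Acad. Sci. Paris S\'er. I} \textbf{298}, 293--296.

\bibitem{CS} Cornea, O. and Shelukhin, E. (2019). Lagrangian cobordism and metric
invariants. \textit{J. Differential Geom.} \textbf{112}, 1--45.

\bibitem{CIL} Crandall, M.; Ishii, H. and Lions, P.-L. (1992). User's guide to viscosity
solutions of second order partial differential equations. \textit{Bull. Amer. Math.
Soc.} \textbf{27}, 1--67.

\bibitem{GL1} Greene, J. and Lobb, A. (2021). The rectangular peg problem. \textit{Ann.
of Math.} \textbf{194}, 509--517.

\bibitem{GL2} Greene, J. and Lobb, A. (2024). Floer homology and square pegs.
arXiv:2404.05179.

\bibitem{GL3} Greene, J. and Lobb, A. (2026). Jordan curves inscribe a positive measure
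of rectangles. arXiv:2604.17116.

\bibitem{Ko} Kova\v{c}, V. (2023). Coloring and density theorems for configurations of a
given volume. arXiv:2309.09973.

\bibitem{KP} Kova\v{c}, V. and Predojevi\'c, B. (2024). Polygons of unit area with
vertices in sets of infinite planar measure. arXiv:2412.11725.

\bibitem{LP} Li, X. and Pan, Y. (2026). Rectangular pegs on Jordan curves of finite
$p$-variation. arXiv:2609.04918.

\bibitem{Ma} Matschke, B. (2014). A survey on the square peg problem. \textit{Notices
Amer. Math. Soc.} \textbf{61}, 346--352.

\bibitem{Me} Meyerson, M. (1981). Balancing acts. \textit{Topology Proc.} \textbf{6},
59--75.

\bibitem{MV} Morales-Fuentes, U. and Villanueva-Segovia, C. (2026). Plane separating
continua inscribe rectangles. arXiv:2609.25574.

\bibitem{Mo} Moser, J. (1965). On the volume elements on a manifold. \textit{Trans. Amer.
Math. Soc.} \textbf{120}, 286--294.

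\bibitem{Ro} Roos, V. (2018). Variational and viscosity operators for the evolutive
Hamilton--Jacobi equation. arXiv:1801.09889.

\bibitem{Sc1} Schwartz, R. (2020). A trichotomy for rectangles inscribed in Jordan
loops. \textit{Geom. Dedicata} \textbf{208}, 177--196.

\bibitem{Sc2} Schwartz, R. (2018). Rectangle sweepouts and coincidences.
arXiv:1809.03070.

\bibitem{Si} Sikorav, J.-C. (1987). Probl\`emes d'intersections et de points fixes en
g\'eom\'etrie hamiltonienne. \textit{Comment. Math. Helv.} \textbf{62}, 62--73.

\bibitem{Sm} Smale, S. (1959). Diffeomorphisms of the 2-sphere. \textit{Proc. Amer. Math.
Soc.} \textbf{10}, 621--626.

\bibitem{Ta} Tao, T. (2017). An integration approach to the Toeplitz square peg problem.
\textit{Forum Math. Sigma} \textbf{5}, e30.

\bibitem{To} Toeplitz, O. (1911). Ueber einige Aufgaben der Analysis situs.
\textit{Verhandlungen der Schweizerischen Naturforschenden Gesellschaft in Solothurn}
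\textbf{4}, 197.

\bibitem{Vi} Viterbo, C. (1992). Symplectic topology as the geometry of generating
functions. \textit{Math. Ann.} \textbf{292}, 685--710.

\end{thebibliography}
\end{document}
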